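\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{step}{Step}
\newcommand\BeginSteps{\setcounter{step}{0}}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{outline}{Outline and conventions}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\IO}{IO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\diag}{diag}
\newcommand\Z{\mathbb{Z}}
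\newcommand\N{\mathbb{N}}
\newcommand\Zs{{}^{*}\mathbb{Z}}
\newcommand\Ns{{}^{*}\mathbb{N}}
\newcommand\Sph{\mathcal{S}_n(\lambda)}
\newcommand\cL{\mathcal{L}}
\newcommand\cP{\mathcal{P}}
\newcommand\cR{\mathcal{R}}

\title{The complex of homologous spheres and finite presentability of the Torelli subgroup of $\Aut(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Torelli subgroup $\IA_n$ of $\Aut(F_n)$ is finitely presented for all $n \geq 4$. Krsti\'c and McCool showed that $\IA_3$ is not, so this settles the question in every rank. The proof rests on two results: the simple connectivity of a complex of homologous spheres, and a refinement of the Carter--Keller bounded generation theorem for $\SL_n(\Z)$ that controls where relations are applied.
\end{abstract}

\section{Introduction}

Let $F_n$ be the free group of rank $n$. The kernel $\IA_n$ of the map $\Aut(F_n) \to \GL_n(\Z)$ is called the \emph{Torelli subgroup}, by analogy with the mapping class group of a surface. Magnus \cite{Magnus} proved in 1935 that it is finitely generated. Day and Putman \cite{DayPutman} gave a topological proof of this, based on the simple connectivity of the complex of partial bases. Their conjecture on the higher connectivity of that complex has since been proved by Br\"uck and Piterman \cite{BruckPiterman}.

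Much less is known about relations. The group $\IA_2$ is free of rank $2$, and Krsti\'c and McCool \cite{KrsticMcCool} proved that $\IA_3$ is not finitely presented. Whether $\IA_n$ is finitely presented for $n \geq 4$ has been a long-standing open problem (see \cite{Ershov}). In this paper we show that it is. We deduce this from a topological theorem and an arithmetic theorem, which we state first.

Let $M_n$ be the connected sum of $n$ copies of $S^1 \times S^2$, so that $\pi_1(M_n) = F_n$. A cooriented embedded $2$-sphere in $M_n$ is dual to a class in $\HH^1(M_n;\Z)$.

\begin{definition}
Let $\lambda \in \HH^1(M_n;\Z)$ be primitive. The \emph{complex of homologous spheres} $\Sph$ has a vertex for each isotopy class of embedded spheres dual to $\lambda$. A set of vertices spans a simplex when the spheres can be made disjoint.
\end{definition}

\begin{maintheorem}\label{theorem:spheres}
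For $n \geq 4$, the complex $\Sph$ is $1$-connected.
\end{maintheorem}

\begin{remark}
The analogous complex of homologous curves on a surface of genus at least $4$ is $1$-connected by a theorem of Putman \cite{PutmanCurves}, whose paper also describes related work of Minahan and Gaifullin. Like Putman's argument, ours descends from the Morse theory that Hatcher and Margalit \cite{HatcherMargalit} carried out on the complex of cycles of Bestvina, Bux and Margalit \cite{BBM}. Graphs of homologous spheres are studied in \cite{Bering}.
\end{remark}

For the arithmetic theorem, consider words in letters $x_{ij}^{\pm 1}$, where $1 \leq i,j \leq n$ and $i \neq j$. Words need not be reduced. A \emph{syllable} is a positive power of a letter, and $|w|$ denotes the least number of syllables into which the word $w$ can be divided. Let $\cR$ be the finite set consisting of the words $xx^{-1}$ for all letters $x$, together with
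\[[x_{ij},x_{kl}] \ \ (j \neq k,\ i \neq l), \qquad [x_{ij},x_{jk}]x_{ik}^{-1} \ \ (i \neq k), \qquad (x_{12}x_{21}^{-1}x_{12})^4.\]
For $n \geq 3$ these relators present $\SL_n(\Z)$, with $x_{ij}$ corresponding to the elementary matrix $e_{ij}$ \cite[\S 10]{Milnor}.

\begin{definition}
For $\mu \geq 0$, let \emph{$\mu$-equivalence} be the equivalence relation on words generated by $u \rho v \sim uv$, where $\rho \in \cR$ and $|u| \leq \mu$. There is no restriction on $v$.
\end{definition}

\begin{maintheorem}\label{theorem:rewriting}
For $n \geq 4$, there exists some $\mu$ such that every word is $\mu$-equivalent to a word with at most $\mu$ syllables.
\end{maintheorem}

\begin{remark}
If the restriction on $u$ is dropped, this becomes the bounded generation theorem of Carter and Keller \cite{CarterKeller}. Our proof uses their way of choosing auxiliary primes, which goes back to Bass, Milnor and Serre \cite{BMS}, and the reduction of modular symbols due to Ash and Rudolph \cite{AshRudolph}. It is phrased using ultraproducts. Compactness arguments of this sort were brought to bounded generation by Carter, Keller and Paige (see \cite{Morris}).
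\end{remark}

Theorems \ref{theorem:spheres} and \ref{theorem:rewriting} lead to our main result. Let $\IO_n$ denote the image of $\IA_n$ in $\Out(F_n)$.

\begin{maintheorem}\label{theorem:main}
For $n \geq 4$, the groups $\IA_n$ and $\IO_n$ are finitely presented. Thus $\IA_n$ is finitely presented if and only if $n \neq 3$.
\end{maintheorem}

\noindent
The following is an immediate consequence.

\begin{corollary}\label{corollary:main}
For $n \geq 4$, the abelian group $\HH_2(\IA_n;\Z)$ is finitely generated, and the preimage in $\Aut(F_n)$ of every finitely presented subgroup of $\GL_n(\Z)$ is finitely presented.
\end{corollary}

\begin{remark}
The closest earlier results are these. Day and Putman \cite{DayPutmanH2} found a presentation of $\IA_n$ that is finite up to the action of $\Aut(F_n)$, and proved that $\HH_2(\IA_n;\Z)$ is finitely generated as a $\GL_n(\Z)$-module. Ershov \cite{Ershov} considered the preimage of the group of matrices that agree with the identity in their first $d$ rows (or columns). He proved that it is finitely presented for $n \geq d+115$, and for $n \geq 26$ when $d=1$. The group $\IA_n$ is the case $d=n$. Corollary \ref{corollary:main} covers all $d$ and all $n \geq 4$. For $d=1$ it answers \cite[Problem 3]{KrsticMcCool}.
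\end{remark}

The role of Theorem \ref{theorem:rewriting} is to reduce finite presentability to a property of a single elementary matrix. This property, \emph{tameness}, is defined in \S\ref{section:tame}. It is a version of the second Bieri--Neumann--Strebel--Renz condition that makes sense for groups not known to be finitely presented.

\begin{maintheorem}\label{theorem:criterion}
Let $1 \to N \to G \to \SL_n(\Z) \to 1$ be exact, where $n \geq 4$, the group $G$ is finitely presented, and $N$ is finitely generated. If the preimage in $G$ of $\langle e_{12} \rangle \cong \Z$ is tame, then $N$ is finitely presented.
\end{maintheorem}

\begin{remark}
The strategy of controlling one transvection and then invoking bounded generation is due to Gaifullin \cite{Gaifullin}, who used it to prove that the homology groups of the Torelli group of a surface are finitely generated in a stable range. There the arithmetic group acts on the homology. It does not act on the relations of $N$, and Theorem \ref{theorem:rewriting} is what compensates for this.
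\end{remark}

Our proof does not produce an explicit finite presentation, and we prove nothing about higher finiteness properties. The theorem of Magnus and Theorem \ref{theorem:main} give the cases $n=3$ and $n=4$ of the following statement, which is suggested by the range in \cite{Gaifullin}.

\begin{conjecture}
The group $\IA_n$ has a classifying space with finite $(n-2)$-skeleton.
\end{conjecture}

\begin{outline}
Tameness is discussed in \S\ref{section:tame}. In \S\ref{section:relations} we prove Theorems \ref{theorem:criterion} and \ref{theorem:main}, granting Theorems \ref{theorem:spheres} and \ref{theorem:rewriting}. Those two theorems are proved in \S\ref{section:spheres} and \S\ref{section:rewriting}, which do not depend on each other.

Maps compose from right to left, and $[g,h] = ghg^{-1}h^{-1}$. The homology class of an element $u$ of a free group is written $[u]$. A \emph{partial basis} is a subset of a free basis. A simplicial action is \emph{without rotations} if every element that preserves a simplex fixes its vertices.
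\end{outline}

\section{Tame homomorphisms}\label{section:tame}

A \emph{graded group} is a group $H$ with a surjective homomorphism $\deg \colon H \to \Z$. We write $H^0$ for the kernel. Homomorphisms between graded groups are required to preserve degrees.

\begin{definition}
A homomorphism $\psi \colon H \to H'$ of graded groups is \emph{tame} if the following holds. For every finitely presented group $L$ and every homomorphism $L \to H$, the composition $L \to H'$ factors through a homomorphism of graded groups $L' \to H'$ with $(L')^0$ finitely presented. A graded group is \emph{tame} if its identity map is.
\end{definition}

\noindent
A homomorphism that factors through a tame group is tame. We also need a weaker notion. Call $H$ \emph{weakly tame} if every finite subset of $H$ lies in a graded subgroup $C$ with $C^0$ finitely generated.

\begin{lemma}\label{lemma:central}
A graded group $H$ with a central element of degree $1$ is tame and weakly tame.
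\end{lemma}
\begin{proof}
We have $H = H^0 \times \Z$, so $H$ is weakly tame. A homomorphism $(\alpha,\beta) \colon L \to H^0 \times \Z$ factors through $\alpha \times \mathrm{id} \colon L \times \Z \to H^0 \times \Z$, so $H$ is tame.
\end{proof}

Our main way of proving tameness is the next lemma. It is modeled on a theorem of Meier, Meinert and VanWyk \cite{MMV} about $\Sigma$-invariants, but the action need not be cocompact.

\begin{lemma}[Gluing lemma]\label{lemma:gluing}
Let $\psi \colon H \to H'$ be a homomorphism of graded groups, and let $H$ act without rotations on a $1$-connected simplicial complex $X$. Assume the following.
\begin{enumerate}
\item The stabilizer of every simplex contains an element of degree $1$.
\item The stabilizer $H_e$ of every edge $e$ is weakly tame.
\item The restriction of $\psi$ to the stabilizer $H_v$ of every vertex $v$ is tame.
\end{enumerate}
Then $\psi$ is tame.
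\end{lemma}
\begin{proof}
Let $\widehat H$ be the fundamental group of the quotient graph of groups for the action on the $1$-skeleton $X^{(1)}$. It acts on the universal cover of $X^{(1)}$, and it is an extension of $H$ by $\pi_1(X^{(1)})$. Since $X$ is $1$-connected, $H$ is obtained from $\widehat H$ by killing elements $r_\tau$ that represent the boundaries of the triangles $\tau$ of $X$. An element of degree $1$ that fixes $\tau$ has a lift $h_\tau \in \widehat H$ that fixes the axis of $r_\tau$ pointwise. Thus $r_\tau$ commutes with an element $h_\tau$ of degree $1$.

Consider a homomorphism $L \to H$ with $L$ finitely presented. Defining it and checking the relations of $L$ uses only finitely many of the $r_\tau$, and only finitely many generators and relations from the standard presentation of $\widehat H$. Finitely many more suffice to check that $[r_\tau,h_\tau]=1$ for these $\tau$. All of this involves only a finite connected subgraph of $X^{(1)}/H$.

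For each edge $e$ of this subgraph, choose a graded subgroup $C = C^0 \rtimes \langle t \rangle$ of $H_e$, with $C^0$ finitely generated, that contains the elements of $H_e$ we have used. There is a finitely presented graded group $L_e$ mapping onto $C$ with $L_e^0$ finitely generated. Indeed, take as generators $t$ and a finite generating set $S$ for $C^0$, and impose relations expressing each $t^{\pm1} s t^{\mp 1}$ as a word in $S$. Next, each $H_v$ is a direct limit of finitely presented groups. We can therefore choose a finitely presented group $L_v \to H_v$ to which we can compatibly lift the generators and relations we have used and the maps $L_e \to H_v$.

Let $P$ be the fundamental group of the resulting finite graph of spaces. Its attaching maps need not be $\pi_1$-injective. By construction, $P$ contains commuting lifts of the relevant $r_\tau$ and $h_\tau$, and $L \to H$ factors through $P / \langle\!\langle r_\tau \rangle\!\rangle$.

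By the third hypothesis, each $L_v \to H'$ factors through some $L_v' \to H'$ with $(L'_v)^0$ finitely presented. Replacing each $L_v$ by $L'_v$ gives a factorization $P \to P' \to H'$. All the vertex and edge groups of $P'$ surject onto $\Z$. The infinite cyclic cover is therefore a graph of spaces over the same finite graph, with finitely presented vertex groups $(L_v')^0$ and finitely generated edge groups $L_e^0$. Hence $(P')^0$ is finitely presented. Finally, $P' = (P')^0 \langle h_\tau \rangle$, so $r_\tau$ has the same normal closure in $P'$ as in $(P')^0$. We can thus take $L' = P'/\langle\!\langle r_\tau \rangle\!\rangle$.
\end{proof}

\section{Relations for $\IA_n$}\label{section:relations}

Throughout this section we assume Theorems \ref{theorem:spheres} and \ref{theorem:rewriting}.

\subsection{The proof of Theorem \ref{theorem:criterion}}

\begin{proof}[Proof of Theorem \ref{theorem:criterion}]
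Write $N = F/R$, where $F$ is free on a finite set $S$. Call a subset of $R$ \emph{small} if it lies in the normal closure in $F$ of a finite subset of $R$. We must show that $R$ is small.

Send each $x_{ij}$ to a preimage in $G$ of $e_{ij}$, so that every word $w$ has a value $\overline w \in G$. For each letter $x$, choose an endomorphism $f_x$ of $F$ that lifts conjugation by $\overline x$. For a word $w = y_1 \cdots y_k$ in letters $y_i$, set $f_w = f_{y_1} \circ \cdots \circ f_{y_k}$.

\BeginSteps
\begin{step}
If $B$ is small and $m \geq 0$, then $\bigcup_{|w| \leq m} f_w(B)$ is small.
\end{step}

By induction on $m$, it is enough to show that $\bigcup_{k \geq 0} f_x^k(B)$ is small for each letter $x = x_{ij}^{\pm1}$ and each finite $B \subset R$. The preimage $H$ of $\langle e_{ij} \rangle$ is conjugate in $G$ to the preimage of $\langle e_{12} \rangle$, so it is tame. It receives a homomorphism from the finitely presented group
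\[L = \langle S, t \mid B, \ \ t s t^{-1} = f_x(s) \text{ for } s \in S \rangle,\]
in which all the sets $f_x^k(B)$ are trivial. Factoring this through $L'$ as in the definition of tameness, we get a factorization $F \to (L')^0 \to N$. Since $(L')^0$ is finitely presented, the second map lifts to $F/R'$ for some small normal subgroup $R'$. After enlarging $R'$, the composition $F \to F/R'$ is the projection. Then $f_x^k(B) \subset R'$ for all $k$.

\begin{step}
If $B$ is small, then so is the union of the $f_w(B)$ over all words $w$.
\end{step}

For $\rho \in \cR$, choose $c_\rho \in F$ mapping to $\overline\rho \in N$, taking $c_\rho = 1$ if $\rho = xx^{-1}$. Define a finite subset of $R$ by
\[B_0 = \{ f_\rho(s)^{-1} c_\rho s c_\rho^{-1} \mid \rho \in \cR,\ s \in S\}.\]
Let $\mu$ be as in Theorem \ref{theorem:rewriting}, and let $R'$ be the normal closure of $\bigcup_{|u| \leq \mu} f_u(B_0)$. This is small by Step 1. If $|u| \leq \mu$, then for every $\rho \in \cR$, every word $v$ and every $y \in F$ we have
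\[f_{u \rho v}(y) \equiv f_u(c_\rho)\, f_{uv}(y)\, f_u(c_\rho)^{-1} \pmod{R'}.\]
Thus $\mu$-equivalent words give conjugate homomorphisms $F \to F/R'$. By Theorem \ref{theorem:rewriting}, every $f_w(B)$ lies in the normal closure of $R' \cup \bigcup_{|w'| \leq \mu} f_{w'}(B)$, which is small by Step 1.

\begin{step}
The group $R$ is small.
\end{step}

Choose finite sets $B_0 \subset B_1 \subset \cdots$ with union $R$, and let $R_i$ be the normal closure of $\bigcup_w f_w(B_i)$. Each $R_i$ is small by Step 2, so it suffices to show that $R_j = R$ for some $j$.

Let $\Phi$ be the free group on the $x_{kl}$. Since $B_0 \subset R_i$, the maps $f_x$ define an action of $\Phi$ on $N_i = F/R_i$, and the elements $c_\rho^{-1}\rho$ of $N_i \rtimes \Phi$ centralize $N_i$. So does their normal closure $K_i$. The groups $(N_i \rtimes \Phi)/K_i$ form a sequence of quotients of the finitely generated group $F * \Phi$, and their direct limit is $G$. Since $G$ is finitely presented, we can fix $i$ with $(N_i \rtimes \Phi)/K_i = G$.

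It follows that $R/R_i = N_i \cap K_i$. This is a central subgroup of $K_i$, and the quotient is $K = \ker(\Phi \to \SL_n(\Z))$. As $K$ is free, this central extension splits. We thus get an exact sequence of $\SL_n(\Z)$-modules
\[0 \longrightarrow R/R_i \longrightarrow K_i^{\mathrm{ab}} \longrightarrow K^{\mathrm{ab}} \longrightarrow 0.\]
The middle module is finitely generated. The relation module $K^{\mathrm{ab}}$ is finitely presented, because $\SL_n(\Z)$ is of type $\mathrm{FP}_3$ \cite{BorelSerre}. Hence $R/R_i$ is a finitely generated module. It is the increasing union of the submodules $R_j/R_i$, so $R_j = R$ for some $j$.
\end{proof}

\subsection{The proof of Theorem \ref{theorem:main}}

We start with an observation that will be used again in \S\ref{section:spheres}.

\begin{lemma}[Squares]\label{lemma:squares}
Let $A$ be a group, and consider a map to a space $X$ from the complete bipartite graph with parts $\{\ell_u\}_{u \in A}$ and $\{r_v\}_{v \in A}$. Let $[u,u';v,v']$ be the image of the square $\ell_u - r_v - \ell_{u'} - r_{v'} - \ell_u$. Assume that $A$ has a generating set $S$, and a generating set $S_z$ for each $z \in S$, such that $[u,uy;v,vz]$ is nullhomotopic for all $u,v \in A$ and $z \in S$ and $y \in S_z$. Then every $[u,u';v,v']$ is nullhomotopic.
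\end{lemma}
\begin{proof}
For fixed $v$ and $v'$, the condition that $[u,u';v,v']$ be nullhomotopic is an equivalence relation on $u$ and $u'$. Hence $[u,u';v,vz]$ is nullhomotopic for all $u,u',v \in A$ and $z \in S$. Now fix $u$ and $u'$ and repeat the argument.
\end{proof}

The next lemma will handle the vertex stabilizers of $\Sph$. For a free group $A$, we view $A \rtimes \Aut(A)$ as the group of permutations $g \mapsto u\phi(g)$ of $A$, where $u \in A$ and $\phi \in \Aut(A)$.

\begin{lemma}\label{lemma:vertex}
Let $A$ be a free group of finite rank at least $3$, and let $a \in \HH_1(A;\Z)$ be primitive. Grade the group
\[W = \{(u,\phi) \in A \rtimes \IA(A) \mid [u] \in \Z a\}\]
by $[u] = \deg(u,\phi)\, a$. Then $W$ is tame.
\end{lemma}
\begin{proof}
Let $K$ be the normal subgroup of $W$ consisting of the maps $g \mapsto ugv$ with $[uv] \in \Z a$. The group $K^0$ is finitely generated: it is generated by the inner automorphisms and the left translations by commutators of basis elements. Let $W/K$ act freely on a $1$-connected simplicial complex. All the stabilizers in $W$ equal $K$, so by Lemma \ref{lemma:gluing} it is enough to prove that the inclusion $K \to W$ is tame.

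Define a simplicial complex $X$ as follows. A vertex is an element of $W$ of degree $1$ together with one of three colors. A simplex is a set of commuting vertices with distinct colors. The group $W$ acts on $X$ by conjugation, without rotations, and every simplex stabilizer has a central element of degree $1$.

Choose a basis $\{c,y_1,\ldots,y_m\}$ of $A$ with $[c] = a$, so $m \geq 2$. Let $\ell_u$ be left translation by $ucu^{-1}$, with the first color. Let $r_v$ be right translation by $vcv^{-1}$, with the second color. These vertices span a $K$-invariant complete bipartite graph $Y \subset X$.

We claim that $[u,uy;v,vz]$ is nullhomotopic whenever $\{c,y,z\}$ is a three-element partial basis. The permutation $g \mapsto ugv^{-1}$ normalizes $W$ and preserves degrees. Conjugating by it, we can assume that $u=v=1$. Extend $\{c,y,z\}$ to a basis, and let $\phi$ send $z$ to $czc^{-1}$ and fix the other basis elements. The map $h(g) = \phi(g)c$ is an element of $W$ of degree $1$. It commutes with the left translations by $c$ and $y$, and with the right translations by $c$ and $z$. Giving $h$ the third color, we get a cone on the square, which proves the claim.

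Since $\ell_{uc} = \ell_u$ and $r_{vc} = r_v$, the square is also nullhomotopic if $y=c$ or $z=c$. Apply Lemma \ref{lemma:squares} with
\[S = S_c = \{c,y_1,\ldots,y_m\} \quad\text{and}\quad S_{y_j} = \{c\} \cup \{y_i,\ y_iy_j \mid i \neq j\}.\]
Squares generate $\pi_1(Y)$, so $\pi_1(Y) \to \pi_1(X)$ is trivial.

Let $X_0$ be the component of $X$ containing $Y$, and let $\widetilde X_0$ be its universal cover. Let $\widetilde W$ be the group of pairs consisting of an element of $W$ that preserves $X_0$ and a lift of its action to $\widetilde X_0$. The stabilizer in $\widetilde W$ of a simplex maps isomorphically to the stabilizer in $W$ of its image. By Lemmas \ref{lemma:central} and \ref{lemma:gluing}, the group $\widetilde W$ is tame. The graph $Y$ lifts homeomorphically to some $\widetilde Y \subset \widetilde X_0$, and each element of $K$ has a unique lift preserving $\widetilde Y$. Thus $K \to W$ factors through $\widetilde W$, so it is tame.
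\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Let $n \geq 4$. As $\IA_n$ is an extension of $\IO_n$ by $F_n$, it is enough to treat $\IO_n$. This group is finitely generated \cite{Magnus,DayPutman}. The preimage $G$ of $\SL_n(\Z)$ in $\Out(F_n)$ has index $2$, so it is finitely presented \cite{Nielsen}. By Theorem \ref{theorem:criterion}, we need only show that the preimage $H \subset G$ of $\langle e_{12} \rangle$ is tame.

Write $e_{12}(v) = v + \lambda(v) a$, where $\lambda$ and $a$ are primitive and $\lambda(a) = 0$. Then $H$ acts on $\Sph$. The spheres of a simplex $\sigma$ are nonseparating and their classes span $\Z\lambda$. They therefore split $F_n$ as a circle of groups with trivial edge groups and nontrivial vertex groups $A_1,\ldots,A_p$, and $\ker \lambda = \bigoplus_i \HH_1(A_i;\Z)$. Since $H$ fixes $\lambda$ and acts trivially on $\ker\lambda$, the stabilizer $H_\sigma$ acts trivially on the circle. In particular, the action is without rotations.

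The outer automorphisms that preserve this splitting and act trivially on the circle form the group $\prod_i A_i \rtimes \Aut(A_i)$; see \cite[\S 4]{Levitt}. On homology, the element $(u_i,\phi_i)_i$ acts by $\phi_i$ on $\HH_1(A_i;\Z)$, and it adds $\sum_i [u_i]$ to the class of a fixed loop that goes once around the circle. Hence
\[H_\sigma = \Big\{(u_i,\phi_i)_i \ \Big|\ \phi_i \in \IA(A_i),\ \sum_i [u_i] \in \Z a\Big\} \quad\text{and}\quad H_\sigma^0 = \prod_i\, [A_i,A_i] \rtimes \IA(A_i).\]
The group $H_\sigma$ has an element of degree $1$ because $a \in \ker \lambda$. The group $H_\sigma^0$ is finitely generated, because $\IA(A_i)$ is finitely generated and contains the inner automorphisms, and $[A_i,A_i]$ is the normal closure in $A_i$ of a finite set. Thus $H_\sigma$ is weakly tame. If $\sigma$ is a vertex, then $A_1$ has rank $n-1 \geq 3$, so $H_\sigma$ is tame by Lemma \ref{lemma:vertex}. Theorem \ref{theorem:spheres} and Lemma \ref{lemma:gluing} now show that $H$ is tame.
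\end{proof}

\section{The connectivity of $\Sph$}\label{section:spheres}

This section proves Theorem \ref{theorem:spheres}. Let $M_{g,s}$ be $M_g$ with $s$ open balls removed, where $M_0 = S^3$. A \emph{sphere system} in $M_{g,s}$ is a possibly empty set of disjoint, pairwise nonisotopic spheres, none of which bounds a ball or is parallel to the boundary. Systems are taken up to isotopy and ordered by inclusion. Cutting along a system gives its \emph{regions}, which are the vertices of its dual graph. We use three standard facts \cite{Laudenbach,CullerVogtmann,Hatcher}.
\begin{itemize}
\item Homotopic sphere systems are isotopic.
\item The systems containing a given system $\Gamma$ correspond to choices of a system in each region of $\Gamma$.
\item The poset of systems in $M_{g,s}$ all of whose regions are simply connected is contractible.
\end{itemize}

We first study the posets that will appear in descending links. Let $M = M_{g,2p}$, with $p$ boundary spheres called \emph{inputs} and the other $p$ called \emph{outputs}. Suppose that $X \subset M$ is a union of regions of a sphere system. Let $\partial X$ be the set of spheres of the system that have $X$ on exactly one side, and define
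\[\kappa(X) = \#\partial X - \#\{\text{inputs in $X$}\} + \#\{\text{outputs in $X$}\}.\]
Call $X$ \emph{reducing} if $\kappa(X) < 0$. Let $\cL(M)$ be the poset of systems that have a reducing union of regions. It is closed under passing to larger systems.

\begin{lemma}\label{lemma:link}
If $p \geq 2$, then $\cL(M)$ is nonempty and connected. If moreover $g+p \geq 4$, then it is $1$-connected.
\end{lemma}
\begin{proof}
Call elements of $\cL(M)$ \emph{compatible} if their union is a sphere system. Two compatible elements are joined by a path through their union. For three compatible elements, the resulting triangle is nullhomotopic.

An \emph{input arc} is a homotopy class of arcs joining two distinct inputs. A regular neighborhood of the arc and these two inputs is cut off by a single sphere. This sphere is an element of $\cL(M)$, which we denote by the same letter as the arc. \emph{Output arcs} give elements of $\cL(M)$ in the same way. By general position, every input arc is compatible with every output arc. We thus get a map to $\cL(M)$ from the complete bipartite graph $\mathcal{A}$ on the input and output arcs.

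A reducing set $X$ contains an input arc. Indeed, $\kappa$ is additive over components, so some component $X'$ has $\kappa(X')<0$. Since $\kappa(M)=0$, we have $\partial X' \neq \emptyset$, so $X'$ contains at least two inputs. Symmetrically, the complement of $X$ contains an output arc. Every element of $\cL(M)$ contains $\partial X$ for some reducing $X$, so $\cL(M)$ is connected.

Next we move loops into $\mathcal{A}$. Every loop in $\cL(M)$ is homotopic to a cyclic sequence $\partial X_0, \partial X_1, \ldots$ in which $X_j$ and $X_{j+1}$ are reducing sets for a common system. We have
\[\kappa(X_j \cap X_{j+1}) + \kappa(X_j \cup X_{j+1}) \leq \kappa(X_j) + \kappa(X_{j+1}),\]
so the intersection or the union is reducing. Inserting it, we can assume that consecutive sets are nested. Choose an input arc $\alpha_j$ in the smaller of $X_j$ and $X_{j+1}$, and an output arc $\beta_j$ in the complement of $X_j$. The triples
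\[\{\partial X_j, \partial X_{j+1}, \alpha_j\}, \qquad \{\partial X_j, \alpha_{j-1}, \beta_j\}, \qquad \{\partial X_j, \alpha_j, \beta_j\}\]
are compatible. Our loop is therefore homotopic to the loop $\beta_0,\alpha_0,\beta_1,\alpha_1,\ldots$ in $\mathcal{A}$.

It remains to contract each square $\alpha - \beta - \alpha' - \beta' - \alpha$ of $\mathcal{A}$ when $g+p \geq 4$. This can be done whenever some reducing set $X$ contains $\alpha$ and $\alpha'$ and misses $\beta$ and $\beta'$, since then $\partial X$ is a cone point.

Assume first that $p \geq 3$. If $\alpha$ and $\alpha'$ join different pairs of inputs, make the four arcs disjoint. We can then take $X$ to be a thin neighborhood of $\alpha \cup \alpha'$ and the inputs that these arcs meet. If $\alpha$ and $\alpha'$ join the same pair, compare both of them with an arc that joins another pair.

Now assume that $p=2$, so $g \geq 2$. Place the four deleted balls inside one ball $B \subset M_g$. This indexes the input arcs $\alpha_u$ and the output arcs $\beta_v$ by elements $u,v \in \pi_1(M_g,B) = F_g$. Let $\{y,z\}$ be a two-element partial basis. There is a sphere with the inputs, $\alpha_1$ and $\alpha_y$ on one side and the outputs, $\beta_1$ and $\beta_z$ on the other. For two standard generators this is a connected sum sphere, and the general case follows because every automorphism of $F_g$ is induced by a diffeomorphism fixing $B$. So $[1,y;1,z]$ is nullhomotopic, in the notation of Lemma \ref{lemma:squares}. Dragging the first input and the first output around loops gives a diffeomorphism of $M$ that takes this square to $[u,uy;v,vz]$, for any given $u$ and $v$. We finish by applying Lemma \ref{lemma:squares} with $S = \{y_1,\ldots,y_g\}$ a basis and $S_{y_j} = \{y_i,\ y_iy_j \mid i \neq j\}$.
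\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:spheres}]
Let $\Gamma$ be a sphere system in $M_n$. A \emph{weighting} of $\Gamma$ is a real $1$-cochain $w$ on the dual graph such that $\sum_{e \in \Gamma} w(e)\, e$ is dual to $\lambda$. Two weightings differ by a coboundary. Let $\cP$ be the poset of systems that have a weighting. It contains every system whose regions are simply connected. By the facts listed above and Quillen's fiber lemma \cite{Quillen}, the inclusion of the poset of such systems into $\cP$ is a homotopy equivalence. So $\cP$ is contractible.

For $\Gamma \in \cP$, let $\|\Gamma\|$ be the minimum of $\sum_e |w(e)|$ over all weightings. Call $w$ \emph{minimal} if it attains this minimum. Enlarging $\Gamma$ cannot increase $\|\Gamma\|$.

Choose a minimal $w$ with smallest support. This support has only one region. Otherwise we could add multiples of the coboundary of one region. The norm would vary linearly, and hence stay constant, until some weight became zero. The spheres in the support thus form a basis for a direct summand of $\HH^1(M_n;\Z)$, so $w$ is integral. Therefore $\|\Gamma\|$ is a positive integer, and it equals $1$ exactly when $\Gamma$ contains a vertex of $\Sph$. Deleting the other spheres shows that the subposet $\cP_1 = \{\Gamma \mid \|\Gamma\| = 1\}$ is homotopy equivalent to $\Sph$.

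Build $\cP$ from $\cP_1$ by adding the remaining systems in lexicographic order of $(\|\Gamma\|, \#\Gamma)$. Distinct systems with the same value are incomparable. The link along which $\Gamma$ is attached is the join $\mathcal{D} * \mathcal{U}$, where
\[\mathcal{D} = \{\Gamma' \in \cP \mid \Gamma' \subsetneq \Gamma,\ \|\Gamma'\| = \|\Gamma\|\} \quad\text{and}\quad \mathcal{U} = \{\Gamma' \supset \Gamma \mid \|\Gamma'\| < \|\Gamma\|\}.\]
It is enough to show that this join is $1$-connected whenever $\|\Gamma\| \geq 2$.

Let $\Gamma^\circ \subset \Gamma$ be the union of the supports of the minimal weightings. If $\Gamma^\circ \neq \Gamma$, then the inclusions $\Gamma' \supset \Gamma' \cap \Gamma^\circ \subset \Gamma^\circ$ contract $\mathcal{D}$, and we are done. Assume therefore that $\Gamma^\circ = \Gamma$. The minimal weightings form a convex set, so one of them, say $w$, is nowhere zero. Coorient the spheres so that $w>0$. Call a boundary sphere of a region an input or an output according as it points into or out of that region. Adding a small multiple of the coboundary of a region cannot lower the norm, so each region $M^i$ has the same number $p_i$ of inputs and outputs. Some $p_i$ is at least $2$, since otherwise the dual graph is a circle and $\|\Gamma\|=1$.

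Consider a system $\Gamma' \supset \Gamma$, given by systems $\Gamma_i$ in the $M^i$, and extend $w$ by zero. By convexity, $\|\Gamma'\| < \|\Gamma\|$ if and only if the norm has a negative one-sided derivative at $w$ in the direction $\delta h$, for some real function $h$ on the regions of $\Gamma'$. This derivative is
\[\sum_{e \in \Gamma' \setminus \Gamma} |\delta h(e)| + \sum_{e \in \Gamma} \delta h(e) = \sum_i \int_{-\infty}^{\infty} \kappa\big(M^i \cap \{h \leq \theta\}\big)\, d\theta.\]
So $\Gamma' \in \mathcal{U}$ if and only if $\Gamma_i \in \cL(M^i)$ for some $i$. Replacing every $\Gamma_i \notin \cL(M^i)$ by the empty system is a decreasing poset map. It deforms $\mathcal{U}$ onto a subposet whose realization is the join of the $\cL(M^i)$. By Lemma \ref{lemma:link}, the poset $\mathcal{U}$ is nonempty and connected.

If $\Gamma$ has more than one region, then $\mathcal{D}$ is nonempty, since some minimal weighting has a support with only one region. Hence $\mathcal{D} * \mathcal{U}$ is $1$-connected. If $\Gamma$ has a single region $M_{g,2p}$, then $g+p = n \geq 4$, so $\mathcal{U}$ is itself $1$-connected by Lemma \ref{lemma:link}.
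\end{proof}

\section{Rewriting words in $\SL_n(\Z)$}\label{section:rewriting}

We recall some background in \S\ref{section:background} and prove Theorem \ref{theorem:rewriting} in \S\ref{section:rewritingproof}.

\subsection{Steinberg groups, primes, and ultraproducts}\label{section:background}

For a commutative ring $A$, the Steinberg group $\St_n(A)$ has generators $x_{ij}(r)$, where $i \neq j$ and $r \in A$, and relations
\begin{gather*}
x_{ij}(r)x_{ij}(r') = x_{ij}(r+r'), \qquad [x_{ij}(r),x_{kl}(r')] = 1 \ \ (j \neq k,\ i \neq l),\\
[x_{ij}(r),x_{jk}(r')] = x_{ik}(rr') \ \ (i \neq k).
\end{gather*}
It maps to $\SL_n(A)$ by sending $x_{ij}(r)$ to the elementary matrix $e_{ij}(r)$. This map is injective on the subgroup generated by the $x_{ij}(r)$ with $i<j$ \cite[\S 9]{Milnor}. We need the following two theorems.

\begin{theorem}[van der Kallen, \cite{vanderKallen}]\label{theorem:vdk}
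For every commutative ring $A$ and every $n \geq 4$, the kernel of $\St_n(A) \to \SL_n(A)$ is central.
\end{theorem}

\begin{theorem}[Linnik, \cite{Linnik}]\label{theorem:linnik}
There is an integer $L$ such that for all $q \geq 2$, every invertible residue class modulo $q$ contains a prime that is at most $q^L$.
\end{theorem}

Fix a nonprincipal ultrafilter on $\N$, and let $\Ns \subset \Zs$ be the ultrapowers of $\N \subset \Z$. A set or function is \emph{internal} if it is an ultraproduct of sets or functions. We use two basic principles (see \cite{Goldblatt}).
\begin{itemize}
\item \emph{Transfer.} A first-order statement that is true in every factor is true in the ultraproduct, with quantifiers ranging over internal objects. Thus elementary number theory and Theorem \ref{theorem:linnik} hold in $\Zs$. Also, induction and recursion over $\Ns$ are valid for internal statements and constructions.
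\item \emph{Saturation.} An internal set that is covered by countably many internal sets is covered by finitely many of them.
\end{itemize}

\subsection{The proof of Theorem \ref{theorem:rewriting}}\label{section:rewritingproof}

\begin{proof}[Proof of Theorem \ref{theorem:rewriting}]
Let $Y_\mu$ be the set of $\mu$-equivalence classes of words. Words act on $Y_\mu$ on the right by concatenation. Define the \emph{length} of a class to be the least number of syllables in a representative. Assume that the theorem is false. Appending a syllable raises length by at most $1$, so each $Y_\mu$ then has elements of all lengths $0,1,\ldots,\mu$.

For $m \in \N$, let $E_m$ be the internal set of elements of length at most $m$ in the ultraproduct of the $Y_\mu$. Set $E = \bigcup_{m \in \N} E_m$. Our assumption implies that
\begin{equation}\label{eqn:unbounded}
E \neq E_m \quad\text{for all } m \in \N.
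\end{equation}
Call a subset of $E$ \emph{bounded} if it lies in $E_m$ for some $m \in \N$. We will contradict \eqref{eqn:unbounded} by showing that $E$ is bounded.

\BeginSteps
\begin{step}
The set $E$ is a quotient group of $\St_n(\Zs)$, and the evaluation map $\pi \colon E \to \SL_n(\Zs)$ has central kernel.
\end{step}

Every Steinberg relation over $\Z$ can be derived from $\cR$ through words whose number of syllables is at most a constant. For the first relation, cancel letters one at a time. For the others, let $x$ and $y$ be letters, and let $z$ be the empty word or a letter commuting with both, such that $xy = yxz$ in $\SL_n(\Z)$. These finitely many identities each have a fixed derivation from $\cR$. To turn $x^ay^b$ into $y^bx^az^{ab}$, move the letters $y$ to the left one at a time, and push each new $z$ to the right end as soon as it appears. The intermediate words have at most eight syllables.

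It follows that letting $x_{ij}(r)$ act by appending $x_{ij}^r$ defines a transitive right action of $\St_n(\Zs)$ on $E$. The stabilizer of the empty word maps trivially to $\SL_n(\Zs)$. By Theorem \ref{theorem:vdk} it is central, and in particular normal. This proves the step.

Multiplication and inversion are internal on each $E_m$, since they can be computed from shortest representatives. We may therefore use induction over $\Ns$ for identities among bounded internal families in $E$.

The relators in $\cR$ hold in $E$, so we regard $\SL_n(\Z)$ as a subgroup of $E$. By induction on $|r|$, the signed permutation matrices in $\SL_n(\Z)$ conjugate the $x_{ij}(r)$ exactly as they conjugate the $e_{ij}(r)$.

\begin{step}
There is a canonical lift to $E$ of $\SL_2(\Lambda)$, for a certain convex subring $\Lambda \subset \Zs$.
\end{step}

Embed $\SL_2$ and $\SL_3$ in the upper left corner of $\SL_n$. Write $\SL_2(\Z) = C_4 *_{C_2} C_6$, and set $\Sigma = C_4 \cup C_6 \subset E$. A \emph{path} is a bounded internal sequence $g_0,\ldots,g_\nu$ in $E$, where $\nu \in \Ns$, such that $g_0=1$ and $g_k^{-1}g_{k+1} \in \Sigma$ for all $k$. Let $D$ be the set of endpoints $g_\nu$ of paths. Paths can be translated, reversed and concatenated, so $D$ is a subgroup. It does not change if $\Sigma$ is replaced by another finite symmetric generating set of $\SL_2(\Z)$.

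The map $\pi$ is injective on $D$. To see this, fix $m$, and prove by induction on $\nu$ that a path in $E_m$ with $\pi(g_\nu)=1$ has $g_\nu = 1$. This is clear for $\nu \leq 1$. For $\nu \geq 2$, the normal form theorem for amalgams gives two consecutive steps in the same factor, and we can delete the term between them.

Set $\Delta = \pi(D) \subset \SL_2(\Zs)$, and let $s \colon \Delta \to D$ be the inverse of $\pi$. We record three properties.
\begin{enumerate}
\item[(a)] \emph{The map $s$ is internal and bounded on every internal subset of $\Delta$.} Indeed, let $\Delta_m$ be the set of $\pi(g_\nu)$ for paths in $E_m$. This set is internal, and so is $s \colon \Delta_m \to E_m$. Now use saturation.
\item[(b)] \emph{Let $\gamma \in \Delta$, and let $(\alpha_k)$ be a bounded internal sequence with $\alpha_0 = 1$ and $\alpha_{k+1} = s(\gamma)\alpha_k$. Then $\gamma^k \in \Delta$ and $\alpha_k = s(\gamma^k)$.} Indeed, by induction $\alpha_k$ commutes with $s(\gamma)$, so we can concatenate the $\alpha_k$-translates of a path to $s(\gamma)$. In particular, $D$ contains all the $x_{12}(r)$ and $x_{21}(r)$.
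\item[(c)] \emph{For distinct $k,l \geq 3$, the group $D$ commutes with $x_{kl}(r)$ and normalizes the groups}
\[U_k^+ = \{x_{1k}(r)x_{2k}(r') \mid r,r' \in \Zs\} \quad\text{and}\quad U_k^- = \{x_{k1}(r)x_{k2}(r') \mid r,r' \in \Zs\}.\]
This holds for elements of $\Sigma$, and it follows for $D$ by induction along paths.
\end{enumerate}
The map $\pi$ is injective on $U_k^{\pm}$, so we identify these groups with their images.

For $h \in \Ns$, let $X_h$ be the set of matrices in $\SL_2(\Zs)$ whose lower left entry has absolute value at most $h$. Define
\[\Lambda = \{r \in \Zs \mid X_{|r|} \subset \Delta\}.\]
This set is convex, and it contains $\Z$ by the Euclidean algorithm. We claim that $X_{h^2} \subset X_h X_h$ for $h \geq 1$. Let $\gamma \in X_{h^2}$ have first column $(a,c)$, where we can assume that $c \neq 0$. Dirichlet's approximation theorem gives coprime $p,q$ with $1 \leq q \leq h$ and $|pc - qa| \leq |c|/h \leq h$. If $\delta \in \SL_2(\Zs)$ has first column $(p,q)$, then $\delta$ and $\delta^{-1}\gamma$ lie in $X_h$, as claimed. Thus $\Lambda$ is closed under squaring, so it is a convex subring. By definition, $\SL_2(\Lambda) \subset \Delta$.

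Any other pair of coordinates $i,j$ gives a group $D_{ij}$ and a lift $s_{ij}$ in the same way. These are permuted by the signed permutation matrices in $\SL_n(\Z)$.

\begin{step}
There is a homomorphism $\sigma \colon \SL_n(\Lambda) \to E$ with $\pi \circ \sigma = \mathrm{id}$ that agrees with each $s_{ij}$ on the corresponding copy of $\SL_2(\Lambda)$.
\end{step}

Let $T \subset \SL_n(\Z)$ be the diagonal subgroup. Let $B \subset \SL_n(\Zs)$ be the upper triangular subgroup, and let $P_i$ be generated by $B$ and $\pi(D_{i,i+1})$. Let $V_i \subset E$ be generated by the $x_{kl}(r)$ with $k<l$ and $(k,l) \neq (i,i+1)$. By (c), the product $V_i D_{i,i+1} T$ is a subgroup of $E$, and it maps isomorphically to $P_i$. This gives lifts $\sigma_i \colon P_i \to E$ that agree on $B$. If $|i-j| \geq 2$, then $D_{i,i+1}$ and $D_{j,j+1}$ commute, by (c) and induction along paths. The same construction then extends $\sigma_i$ and $\sigma_j$ to a lift of $\langle P_i,P_j \rangle$.

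The cosets $gB$ are the complete flags of summands of $\Zs^n$, which we call \emph{chambers}. Suppose that two chambers $gB$ and $g'B$ differ only in their terms of rank $i$. Their \emph{height} is the absolute value of the $(i+1,i)$ entry of $g^{-1}g'$. Equivalently, the two terms give lines in a subquotient of rank $2$, and the height is the index of the sum of these lines. If the height lies in $\Lambda$, then $g^{-1}g' \in P_i$.

Consider a finite closed gallery $g_0B,\ldots,g_lB$ with $g_l = g_0$, all of whose heights lie in $\Lambda$. If its $j$th step has type $i_j$, define its \emph{holonomy} to be
\[\sigma_{i_1}(g_0^{-1}g_1) \cdots \sigma_{i_l}(g_{l-1}^{-1}g_l) \in \ker \pi.\]
Since $\ker\pi$ is central, this does not depend on the representatives $g_j$ or on the starting point. It is also invariant under translation.

The ring $\Lambda$ is a B\'ezout domain, since by convexity it contains greatest common divisors and B\'ezout coefficients. So $\SL_n(\Lambda)$ acts transitively on the chambers of the Tits building over the fraction field of $\Lambda$, and it is generated by the groups $P_i \cap \SL_n(\Lambda)$. To construct $\sigma$, we must show that closed galleries in this building have trivial holonomy. By a theorem of Tits \cite[Theorem 4.3]{Ronan}, every closed gallery is a product of conjugates of closed galleries lying in residues of rank $2$. Residues of type $\{i,j\}$ with $|i-j| \geq 2$ were dealt with above.

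The chambers in a residue of type $\{i,i+1\}$ are the edges of the incidence graph of lines and planes in a free module of rank $3$. Because the $\sigma_i$ are homomorphisms, holonomy is a homomorphism on the first homology of any subgraph in which adjacent edges have heights in $\Lambda$. The homology of the incidence graph is generated by its apartments. These are the hexagons $[v_1,v_2,v_3]$ formed by the lines and planes spanned by three independent primitive vectors. It is therefore enough to fix a positive $h \in \Lambda$ and prove the following:
\begin{quote}
If $v_1,v_2,v_3 \in \Zs^3$ are primitive and $d = |\det(v_1,v_2,v_3)|$ satisfies $1 \leq d \leq h$, then $[v_1,v_2,v_3]$ has trivial holonomy.
\end{quote}
All the heights in such a hexagon divide $d$. By (a), its holonomy is an internal function of $(v_1,v_2,v_3)$, so we can use induction on $d$.

If $d=1$, we can translate the hexagon so that all the $g_j$ lie in $\SL_n(\Z)$, and the holonomy is trivial. If $d>1$, we follow \cite{AshRudolph} and choose a primitive vector $v_0 = \sum t_j v_j \in \Zs^3$ with $0 \leq t_j < 1$. It is not proportional to any of $v_1,v_2,v_3$. Consider the finite subgraph formed by the lines and planes spanned by $v_0,\ldots,v_3$. The height of any two adjacent edges divides a nonzero determinant of three of these vectors, so it is at most $d$. In the homology of this subgraph we have
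\[[v_1,v_2,v_3] = [v_0,v_2,v_3] + [v_1,v_0,v_3] + [v_1,v_2,v_0],\]
where dependent triples contribute $0$. The determinants on the right are smaller than $d$, which completes the induction.

We thus get a homomorphism $\sigma$ that agrees with the $\sigma_i$. It restricts to the inclusion on $\SL_n(\Z)$. Conjugating by signed permutation matrices shows that it agrees with every $s_{ij}$. In particular, $\sigma(e_{ij}(r)) = x_{ij}(r)$ for $r \in \Lambda$.

\begin{step}
There is some $m \in \N$ with the following property. Let $A = \left(\begin{smallmatrix} a & b \\ c & d \end{smallmatrix}\right) \in \SL_2(\Lambda)$ with $c>0$, and let $k \in \Ns$ satisfy $a^k \equiv \pm 1 \pmod c$. Then $A^k \in \Delta$ and $s(A^k) \in E_m$.
\end{step}

Assume first that $c=1$. Conjugating by $e_{12}(-a)$, we can assume that $A = \left(\begin{smallmatrix} 0 & -1 \\ 1 & t \end{smallmatrix}\right)$. Then $\tau = s(A)$ is a fixed element of $\SL_2(\Z)$ times $x_{12}(t)$. Let $J \in \SL_3(\Z)$ exchange the first two basis vectors and negate the third. We have $JAJ^{-1} = A^{-1}$, and hence $J \tau J^{-1} = \tau^{-1}$. Fix an expression $J = q_1 \cdots q_l$ in which each $q_i$ is an integer matrix in $U_3^+ \cup U_3^-$. For $j \in \Ns$, define
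\[\beta_j = (A^j q_1 A^{-j}) \cdots (A^j q_l A^{-j})\, J^{-1} \in E.\]
Here each parenthesis is computed as a matrix and regarded as an element of $U_3^{\pm} \subset E$. The sequence $(\beta_j)$ is internal, and it is bounded independently of $A$. We have $\beta_0=1$, and by (c),
\[\beta_{j+1} = \tau \beta_j J \tau^{-1} J^{-1} = \tau \beta_j \tau.\]
By induction $\beta_j$ commutes with $\tau$, so $\beta_{j+1} = \tau^2 \beta_j$. By (b), we get $s(A^{2j}) = \beta_j$ and $s(A^{2j+1}) = \tau\beta_j$. This proves the case $c=1$.

Now let $c>1$, and set
\[A' = \diag(c,1)\, A \diag(c,1)^{-1} = \begin{pmatrix} a & bc \\ 1 & d \end{pmatrix}.\]
The previous case applies to all the powers of $A'$. For each $u$ coprime to $c$ with $|u|<c$, choose internally a matrix
\[Z_u = \begin{pmatrix} * & 0 & u \\ 0 & 1 & 0 \\ * & 0 & c \end{pmatrix} \in \SL_3(\Lambda)\]
whose entries have absolute value at most $c$. If $u = \pm 1$, take the upper left entry to be $0$. Then $Z_{\pm 1}$ is a signed permutation matrix times an elementary matrix, so $\sigma(Z_{\pm 1})$ is bounded independently of $A$.

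We claim that if $u' \equiv au \pmod c$, then
\begin{equation}\label{eqn:pass}
A Z_u = p\, Z_{u'}\, q\, A'
\end{equation}
for some $p \in U_3^+$ and $q \in U_3^-$ with entries in $\Lambda$. Indeed, the third column of $AZ_u$ is $(au,cu,c)$. Taking $p = e_{13}((au-u')/c)\, e_{23}(u)$, the matrix $Q = Z_{u'}^{-1} p^{-1} A Z_u$ fixes the third basis vector. Let $Q_0$ be its upper left $2 \times 2$ block. The corresponding block of both $Z_u^{-1}$ and $Z_{u'}^{-1}$ is $\diag(c,1)$. Comparing blocks in $Q Z_u^{-1} = Z_{u'}^{-1} p^{-1} A$ gives $Q_0 \diag(c,1) = \diag(c,1) A$. So $Q_0 = A'$, which proves the claim.

Choose an internal sequence $u_0,\ldots,u_k$ with $u_j \equiv a^j \pmod c$ and $|u_j|<c$, such that $u_0 = 1$ and $u_k = \pm 1$. Define $p_j \in U_3^+$ and $q_j \in U_3^-$ recursively by $p_0=q_0=1$ and
\[p_{j+1} = (A p_j A^{-1})\, p, \qquad q_{j+1} = q\, (A' q_j (A')^{-1}),\]
where $p$ and $q$ come from \eqref{eqn:pass} with $(u,u') = (u_j,u_{j+1})$. Set
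\[\alpha_j = p_j\, \sigma(Z_{u_j})\, q_j\, s((A')^j)\, \sigma(Z_1)^{-1} \in E.\]
By (a), applied to $s$ and $s_{13}$, this sequence is internal and bounded. We have $\alpha_0=1$. Applying $\sigma$ to \eqref{eqn:pass} and using (c) gives $\alpha_{j+1} = s(A) \alpha_j$. By (b), we conclude that $A^k \in \Delta$ and $s(A^k) = \alpha_k$. Since $u_k = \pm 1$, each of the five factors of $\alpha_k$ is bounded independently of $A$ and $k$.

\begin{step}
The set $s(\SL_2(\Lambda))$ is bounded.
\end{step}

Consider $A = \left(\begin{smallmatrix} a & b \\ c & d \end{smallmatrix}\right) \in \SL_2(\Lambda)$. We modify $A$ by at most three elementary operations over $\Lambda$, each of which changes the length of $s(A)$ by at most $1$. The primes we choose can be taken in $\Lambda$ by Theorem \ref{theorem:linnik}, because $\Lambda$ is a convex subring.

First make $a$ odd, by adding the second column to the first if necessary. Next add a multiple of the first column to the second so that $b$ is a prime with $b \equiv 3 \pmod 4$. Put $h = (b-1)/2$, which is odd. Since $bc \equiv -1 \pmod a$ and $b \equiv 1 \pmod h$, we have $c \equiv -1$ modulo $\gcd(a,h)$. We can therefore add a multiple of the first row to the second so that $c$ is a prime with $c \equiv -1 \pmod h$.

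Now $\gcd(c-1,h) = 1$, so there are $k,k' \in \Ns$ with $k-k'=1$ such that $c-1$ divides $k$ and $h$ divides $k'$. Fermat's little theorem gives $a^k \equiv 1 \pmod c$ and $d^{k'} \equiv \pm 1 \pmod b$. Apply Step 4 to $A$ and to $JAJ^{-1} = \left(\begin{smallmatrix} d & c \\ b & a \end{smallmatrix}\right)$. It bounds $s(A^k)$ and $s(A^{k'})$ independently of $A$, and hence also $s(A) = s(A^k)s(A^{k'})^{-1}$.

\begin{step}
We have $\Lambda = \Zs$, and $E$ is bounded.
\end{step}

Let $h \in \Lambda$ be nonnegative. Every element of $X_h$ has the form $e_{12}(r) A\, e_{12}(r')$ with $A \in \SL_2(\Lambda)$. By Step 5, the set $s(X_h)$ is bounded independently of $h$. The Euclidean algorithm on the bottom row joins every element of $X_h$ to the identity by an internal sequence that stays in $X_h$ and has steps in a fixed finite subset of $\SL_2(\Z)$. Apply $s$ to this sequence, using (a), and subdivide its steps into elements of $\Sigma$. This shows that $X_h \subset \Delta_m$ for some $m \in \N$ that does not depend on $h$.

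Consequently $\Lambda = \{r \mid X_{|r|} \subset \Delta_m\}$, which is an internal set. It is also a subring, so $\Lambda = \Zs$ by induction. The image of $\sigma$ therefore contains all the $x_{ij}(r)$, so it equals $E$. The building has diameter $\binom{n}{2}$, so every element of $\SL_n(\Zs)$ is a product of at most $\binom{n}{2}$ elements of the $P_i$. Each set $\sigma(P_i) = V_i D_{i,i+1} T$ is bounded by Step 5. Hence $E$ is bounded, which contradicts \eqref{eqn:unbounded}.
\end{proof}

\end{document}
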